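# Stronger inapproximability for the traveling salesman problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that it is NP-hard to approximate metric TSP within 51/50, asymmetric TSP within 32/31, and graphic TSP within 124/123. The previous bounds were 111/110, 75/74 and 2639/2634. We adapt a soundness criterion that Ni introduced for Max-k-Cut. It replaces majority decoding, and this lets us use much smaller amplifiers.

## 1. Introduction

Given a connected graph with positive edge lengths, *metric TSP* asks for a shortest closed walk visiting every vertex. We call such a walk a *tour*. *Graphic TSP* is the case of unit lengths. *Asymmetric TSP* is the same problem in strongly connected digraphs.

Improving the explicit hardness bounds for these problems is a long-standing challenge, surveyed in [6]. The best previous bounds that we know of are as follows, each up to an arbitrarily small ε.

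- **Metric TSP.** The bound 220/219 of Papadimitriou and Vempala [13] was improved to 185/184 by Lampis [9], to 123/122 by Karpinski, Lampis and Schmied [7], to 117/116 by Chlebík and Chlebíková [2], and to **111/110** by Nagda, Raghavan and Thakurta [11].
- **Asymmetric TSP.** The bound 117/116 of [13] was improved to **75/74** in 2013 [7].
- **Graphic TSP.** Hardness transfers from (1,2)-TSP [8]. There, Liu, Spalding-Jamieson and Zheng [10] recently improved the bound 535/534 of Karpinski and Schmied to **2639/2634**.

**Theorem 1.** It is NP-hard to approximate

1. metric TSP within 51/50;
2. asymmetric TSP within 32/31;
3. graphic TSP within 124/123.

In each case the excess over 1 more than doubles. The reductions are deterministic, and the only hardness result they use is Håstad's theorem. We do not determine the exact thresholds. For metric TSP, the known algorithms achieve slightly less than 3/2 [5].

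**Method.** The reductions in [2, 7, 9, 11] start from linear equations and replace each variable by an *amplifier*, following Berman and Karpinski [1]. The amplifier is strong enough that the copies of the variable can be rounded to a common value at no loss. In the best of these reductions, amplifiers account for most of the tour length.

Ni [12] observed that a colouring of the variables by finitely many colours can be decoded into many assignments, including their negations. In a NO instance, the colour pattern of an equation is therefore almost independent of its right-hand side. So it suffices to bound the cost of a single pattern, averaged over all right-hand sides.

We apply this idea with a colour that records *how inconsistent an amplifier is*. We never round the amplifier. An entropy estimate shows that any three colours are expensive on average over the two right-hand sides. This gives a hard intermediate problem (Section 5), which small gadgets convert to TSP (Section 6).

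Throughout, logarithms are natural, H is the binary entropy function, and KL(q‖μ) is the relative entropy between Bernoulli distributions. We fix

$$p=3/4,\qquad \ell=0.003 .$$

## 2. The source problem and the criterion

We use Håstad's theorem [3] in its bounded-occurrence form, as in [7, Theorem 2].

**Theorem 2 (Håstad).** For every ε > 0 there is a B such that the following is NP-hard. The input is a system of m equations $x_u+x_v+x_w=t$ over $\mathbb F_2$, each in three distinct variables, with each variable in at most B equations. The task is to distinguish:

- YES: some assignment satisfies at least (1−ε)m equations;
- NO: every assignment satisfies at most (1/2+ε)m equations.

The next lemma is the Boolean analogue of Ni's criterion [12, Section 4].

**Lemma 3.** Let Γ be finite, and let $V_0,V_1:\Gamma^3\to\mathbb R$ be symmetric in their three arguments. There is a constant C, depending only on $V_0$ and $V_1$, such that for every NO instance and every colouring χ of its variables by Γ,

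$$\mathbb E_e\,V_{t_e}(\chi(e))\ \ge\ \min_{\gamma\in\Gamma^3}\frac{V_0(\gamma)+V_1(\gamma)}2-C\varepsilon .$$

Here e is a uniformly random equation, $t_e$ is its right-hand side, and χ(e) is the triple of colours of its variables.

*Proof.* Given $f:\Gamma\to[-1,1]$, choose the variables independently with $\mathbb E(-1)^{x_v}=f(\chi(v))$. The NO condition gives

$$\mathbb E_e\,(-1)^{t_e}f^{\otimes3}(\chi(e))\le2\varepsilon .$$

Applying this to −f as well bounds the absolute value by 2ε.

By polarization, the functions $f^{\otimes3}$ span the symmetric functions on $\Gamma^3$. Writing $W=(V_0-V_1)/2$ as a linear combination of them gives $|\mathbb E_e(-1)^{t_e}W(\chi(e))|\le C\varepsilon$. Finally, $V_t=(V_0+V_1)/2+(-1)^tW$. ∎

## 3. Potential functions

Each row of the following table specifies an interval and four exact parameters. The intervals cover [0, 1/2].

| i | interval $I_i$ | β | r | s | μ |
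|---|---|---|---|---|---|
| 1 | [0, .02] | 8 | .324 | .023 | .013 |
| 2 | [.02, .055] | 6 | .452 | .083 | .060 |
| 3 | [.055, .11] | 4.6 | .535 | .165 | .118 |
| 4 | [.11, .18] | 3.6 | .6 | .28 | .192 |
| 5 | [.18, .27] | 3 | .68 | .424 | .274 |
| 6 | [.27, .38] | 2.8 | .8 | .6 | .358 |
| 7 | [.38, .5] | 2.6 | .92 | .85 | .454 |

For each row put

$$x=e^{-\beta},\quad P=1+6xr^2+r^4,\quad Q_0=1+3xs^2,\quad Q_1=3xs+s^3,\quad \lambda=\ln\frac{1-\mu}{\mu}.$$

Let G be the minimum of $3H(a)+3a\ln(rs)$ over $a\in I_i$. By concavity, it is attained at an endpoint.

We need the following three quantities to be nonnegative:

$$\begin{aligned}
S_1&=G-\tfrac34\ln P-\ln Q_0+\ln(1-\mu)-p\beta\mu^2+\ell\beta,\\
S_2&=\ln(Q_0/Q_1)-\lambda-p\beta(1-2\mu),\\
S_3&=\frac{\lambda}{2\mu(1-\mu)(1-2\mu)}-(p\beta)^2 .
\end{aligned}$$

Direct substitution gives the rounded values below. This is the only numerical verification in the paper.

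| i | G | ln P | ln Q₀ | ln Q₁ | λ | S₁ | S₂ | S₃ |
|---|---|---|---|---|---|---|---|---|
| 1 | 0 | .0112 | .0000 | −10.2512 | 4.3297 | .0015 | .0775 | 137.2 |
| 2 | .0971 | .0438 | .0001 | −6.7346 | 2.7515 | .0042 | .0232 | 7.47 |
| 3 | .2384 | .0946 | .0008 | −4.6599 | 2.0115 | .0069 | .0134 | .75 |
| 4 | .4509 | .1728 | .0064 | −3.1032 | 1.4371 | .0130 | .0094 | .23 |
| 5 | .7424 | .3015 | .0265 | −1.9693 | .9744 | .0096 | .0044 | .36 |
| 6 | 1.1553 | .4966 | .0636 | −1.1225 | .5841 | .0153 | .0057 | .06 |
| 7 | 1.7106 | .7389 | .1493 | −.2187 | .1845 | .0079 | .0041 | .24 |

For $q\in[0,1]$ define, with the parameters of row i,

$$\varphi_i(q)=p\big(\mu^2+(1-2\mu)q\big)+\frac{\mathrm{KL}(q\|\mu)}{\beta}-\ell,\qquad \varphi_{-i}(q)=\varphi_i(1-q).$$

Our set of colours is $\Gamma=\{\pm1,\dots,\pm7\}$. Write $\tau(q,q')=q+q'-2qq'$ for the probability that independent bits with means q and q′ differ.

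**Lemma 4.**

(a) For $a\in I_i$ and $q\in[0,1]$,

$$F_i(a,q):=3H(a)+3a\ln(rs)-\tfrac34\ln P-H(q)-(1-q)\ln Q_0-q\ln Q_1\ \ge\ \beta\varphi_i(q).$$

(b) For $\gamma\in\Gamma$ and $q,q'\in[0,1]$,

$$\varphi_\gamma(q)+\varphi_\gamma(q')\ \ge\ p\,\tau(q,q')-2\ell .$$

*Proof.* (a) Substituting $-H(q)=\mathrm{KL}(q\|\mu)+\ln(1-\mu)-\lambda q$ gives

$$F_i(a,q)-\beta\varphi_i(q)\ge S_1+qS_2\ge0 .$$

(b) Since $\tau(1-q,1-q')=\tau(q,q')$, we may assume γ = i > 0. The left side minus the right side equals

$$2p(q-\mu)(q'-\mu)+\frac{\mathrm{KL}(q\|\mu)+\mathrm{KL}(q'\|\mu)}{\beta}.$$

By symmetry, only the case q < μ < q′ needs an argument. Since μ < 1/2,

$$\mathrm{KL}(q\|\mu)\ge\frac{(q-\mu)^2}{2\mu(1-\mu)},\qquad 
\mathrm{KL}(q'\|\mu)\ge\frac{\lambda\,(q'-\mu)^2}{1-2\mu}.$$

The first bound holds because the second derivative $1/(q(1-q))$ decreases on (0, μ]. The second is due to Hoeffding [4, Theorem 1]. By AM–GM and $S_3\ge0$, the two divergences sum to at least $2p\beta(\mu-q)(q'-\mu)$. ∎

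## 4. A small amplifier

Let D ≥ 1, let N be a multiple of 8, and put M = DN. A *(D,N)-amplifier* is a bipartite multigraph with M *outer nodes* of degree 3 and 3M/4 *inner nodes* of degree 4. Each outer node also has a fourth, dangling edge, called its *contact*. The contacts are partitioned into D *blocks* of size N.

A *state* assigns a bit to every edge, including the contacts, so that every node sees an even number of ones. A node is *defective* if its four bits are not all equal. Let def(z) be the number of defective nodes in state z. Let $q_j(z)$ be the fraction of ones in block j.

**Lemma 5.** Fix D, L and η > 0. For every sufficiently large multiple N of 8, there is a (D,N)-amplifier with the following properties.

1. For every state z there is a colour γ ∈ Γ with
$$\mathrm{def}(z)\ge N\sum_{j=1}^D\big(\varphi_\gamma(q_j(z))-\eta\big).$$
2. The edges, including the contacts, can be labelled by $\mathbb F_2^2$ so that every node sees all four labels and every block contains each label N/4 times.
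3. There are $O_L(1)$ cycles of length at most L. Two parallel edges count as a cycle.

*Proof.* Match the 3M non-contact half-edges of the outer nodes to the 3M half-edges of the inner nodes by a uniformly random bijection. Independently, choose the partition into blocks uniformly at random.

*Property 1.* Condition on the partition. Let a be the fraction of ones among the 3M non-contact edges. Complementing a state preserves its defects and replaces each $q_j$ by $1-q_j$. It therefore suffices to treat a ≤ 1/2, as the negative colours then handle a > 1/2.

Fix $a,q_1,\dots,q_D$, and choose a row i with $a\in I_i$. We count assignments of bits to half-edges that have even parity at each node, with weight x for each defective node.

Mark each non-contact one by a factor r at an inner node, and by a factor s at an outer node. An inner node then has generating function P. An outer node with contact bit b has generating function $Q_b$. Hence the weighted counts on the two sides, with 3Ma non-contact ones on each, are at most

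$$r^{-3Ma}P^{3M/4}\qquad\text{and}\qquad s^{-3Ma}\prod_{j}\Big(e^{H(q_j)}Q_0^{1-q_j}Q_1^{q_j}\Big)^N .$$

The random bijection respects a given pair of such assignments with probability

$$\binom{3M}{3Ma}^{-1}\le(3M+1)e^{-3MH(a)}.$$

Summing over states with the given parameters and using Lemma 4(a),

$$\mathbb E\sum_z e^{-\beta\,\mathrm{def}(z)}\le(3M+1)\,e^{-N\sum_jF_i(a,q_j)}\le(3M+1)\,e^{-\beta N\sum_j\varphi_i(q_j)} .$$

By Markov's inequality, the probability that some such state violates the inequality in Property 1 for γ = i is at most $(3M+1)e^{-\beta\eta M}$. There are at most $(3M+1)(N+1)^D$ choices of parameters. So Property 1 fails with probability exponentially small in N.

*Properties 2 and 3.* There are $O_k(M^k)$ potential cycles of length k, each present with probability $O_k(M^{-k})$. Thus Property 3 holds with probability at least 1/2.

Condition on any graph with Property 3. By König's theorem, its non-contact edges have a proper edge-colouring with the four labels. Fix one, and give each contact the label missing at its node. Each label occurs on exactly 3M/4 non-contact edges, hence on exactly M/4 contacts.

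Let $n_{jc}$ be the number of contacts with label c in block j. Under the random partition, a feasible table $(n_{jc})$ has probability proportional to $1/\prod n_{jc}!$. The table with all entries N/4 is therefore the most likely one. Its probability is at least $(N+1)^{-4D}$.

So Properties 2 and 3 hold together with probability at least $\frac12(N+1)^{-4D}$. For large N this exceeds the failure probability of Property 1. ∎

## 5. A hard intermediate problem

A *network* is a loopless multigraph in which every edge e has a direction and a *polarity* $\pi_e\in\mathbb F_2$. Its nodes are of two kinds.

- A *copy node* has degree 4. For each polarity, it has one incoming and one outgoing edge.
- A *check node* has degree 3, and its neighbours are copy nodes. Its edges are neither all incoming nor all outgoing. Its *right-hand side* is the sum of their polarities.

A *state* assigns a bit $z_e$ to every edge so that every copy node sees an even number of ones. A copy node is *defective* if its four bits are not all equal. A check node is *violated* if its three bits do not sum to its right-hand side. The *cost* of a state is

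$$\#\{\text{defective copy nodes}\}+p\cdot\#\{\text{violated check nodes}\}.$$

**Proposition 6.** Fix δ > 0. Consider networks with n check nodes, 21n/4 copy nodes, and at most δn pairwise vertex-disjoint cycles, ignoring directions. It is NP-hard to distinguish:

- YES: some state has no defective node and at most δn violated checks;
- NO: every state has cost at least (0.366 − δ)n.

*Proof.* **The cost of a colour pattern.** For $t\in\mathbb F_2$ define

$$V_t(\gamma_1,\gamma_2,\gamma_3)=\min_Y\Big[\sum_{k=1}^3\varphi_{\gamma_k}\big(\Pr[Y_k=1]\big)+p\Pr[Y_1+Y_2+Y_3\ne t]\Big],$$

where Y ranges over random vectors in $\mathbb F_2^3$. Both functions are symmetric.

Fix a triple of colours. Let Y and Y′ be independent minimizers for t = 0 and t = 1. In every outcome, either Y has sum 1, or Y′ has sum 0, or $Y_k\ne Y'_k$ for some k. Lemma 4(b) therefore gives

$$V_0+V_1\ge p\Big(\sum_k\Pr[Y_k\ne Y_k']+\Pr\big[\textstyle\sum_kY_k=1\big]+\Pr\big[\sum_kY'_k=0\big]\Big)-6\ell\ge p-6\ell=0.732. \tag{1}$$

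**Parameters.** Let C be the constant of Lemma 3 for these functions. Choose ε ≤ δ with Cε ≤ δ/2, and take B from Theorem 2. Put η = δ/6 and choose L ≥ 13/δ. Finally, choose N large enough for Lemma 5 to apply for every D ≤ B. The amplifiers have constant size, so exhaustive search finds them.

**Construction.** Take an instance of Theorem 2 with m equations. Replace each variable that occurs in D equations by a (D,N)-amplifier, with one block assigned to each of these equations.

An edge with label (π, d) gets polarity π. It is directed away from its outer node if d = 0, and towards it if d = 1. All amplifier nodes thereby become copy nodes.

For an equation with right-hand side t, group the contacts of its three blocks into N triples, with one contact from each block per triple. For each $(\pi,\pi',d)\in\mathbb F_2^3$, use N/8 triples with labels

$$(\pi,d),\qquad(\pi',d),\qquad(\pi+\pi'+t,\ d+1).$$

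This uses each label N/4 times in each block, as Property 2 allows. Join each triple to a new check node, which then has right-hand side t. There are n = Nm check nodes and $\frac74\cdot3n$ copy nodes.

**Few disjoint cycles.** Reserve the contacts for each of the eight types of triple, and add the check nodes one at a time. The current graph has maximum degree 4, so a ball of radius L has fewer than $4^{L+1}$ nodes.

While more than $2\cdot4^{L+1}$ triples of the current type remain to be formed, we can choose three outer nodes at pairwise distance greater than L. Form the remaining triples arbitrarily and call their check nodes *exceptional*.

If a cycle of length at most L contains check nodes, the last one added is exceptional. There are $O_L(m)$ exceptional nodes, and $O_L(m)$ short cycles inside amplifiers. The network has 25n/4 nodes. So any family of disjoint cycles has size at most $25n/(4L)+O_L(m)$, which is at most δn for large N.

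**YES case.** Give all edges of each amplifier the value of its variable. No node is defective, and at most εn checks are violated.

**NO case.** Fix a state. Give each variable v the colour χ(v) supplied by Property 1 for its amplifier.

For an equation e, let $Y^e$ be the triple of bits at a uniformly random one of its N check nodes. The means of its coordinates are the fractions of ones in its three blocks. Sum Property 1 over the variables and regroup the terms by equation. The cost of the state is at least

$$N\sum_e\Big[\sum_{v\in e}\varphi_{\chi(v)}\big(\Pr[Y^e_v=1]\big)+p\Pr\Big[\sum_{v\in e}Y^e_v\ne t_e\Big]-3\eta\Big]\ \ge\ n\big(\mathbb E_eV_{t_e}(\chi(e))-3\eta\big).$$

By Lemma 3 and (1), this is at least $(0.366-C\varepsilon-3\eta)n\ge(0.366-\delta)n$. ∎

## 6. From networks to tours

We view a tour as a connected spanning Eulerian multigraph. An edge is *odd* or *even* according to the number of times the tour traverses it. In digraphs we count both directions together.

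We use subdivided edges as in [13, 9, 7]. A *K-path of length w*, for K ≥ 2, consists of K edges of length w/K whose interior vertices have no other neighbours. In a digraph, each of these edges is present in both directions.

In a tour, all edges of a K-path have the same parity, and at most one is unused. Hence

$$\text{an odd $K$-path costs at least } w,\quad\text{and an even one at least } 2w(1-1/K)\ge w. \tag{2}$$

For each version of TSP we convert a network from Proposition 6 into an instance with the following two properties, for a constant b.

- **Completeness.** In the YES case there is a tour of length at most (b + O(δ))n.
- **Soundness.** Every tour of length T yields a state of cost at most T − bn + O(δn).

Since δ is arbitrary, these imply NP-hardness of approximation within every factor below 1 + 0.366/b. In the two weighted constructions we take K ≥ 1/δ.

### 6.1 Metric TSP

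Create one *hub* vertex and the following gadgets.

- A copy node becomes two *ports* $u_0,u_1$, joined by two K-paths of length 1. This is the two-variable gadget of [7], with different weights.
- A check node becomes two vertices R and o, an edge Ro of length 1/2, and two K-paths of length p from o to the hub.
- A network edge e becomes an undirected edge of length 1. It is attached to port $u_{\pi_e}$ at a copy node, and to R at a check node.

Put $b=3\cdot\frac{21}4+(1+2p)=18.25$.

**Completeness.** Use once each network edge with $z_e+\pi_e=1$, and use every K-path once. Count half of each used network edge at each end.

At a copy node, the two used network edges meet the same port. The gadget therefore has even degrees and costs 3.

A satisfied check has zero or two used network edges. If it has zero, use Ro twice. In both cases it costs 1 + 2p. At a violated check, use Ro once and double one of the two paths, at extra cost O(1).

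All degrees are now even. The components not containing the hub correspond to disjoint cycles of the network, so there are at most δn of them. The underlying graph is connected, and doubling an edge between two components merges them at cost at most 2. This proves completeness.

**Soundness.** Given a tour, define z by letting $z_e+\pi_e$ be the parity of e. A tour crosses every cut an even number of times, so z is a state. A copy node is non-defective exactly when its odd network edges are the two edges at one port. A check is violated exactly when it has an odd number of odd network edges.

Contract each copy gadget to a vertex. Contract everything outside the copy gadgets and the vertices R to a *root*. Choose a spanning tree of the contracted tour, rooted there. Charge the length of the tour as follows.

- Each gadget pays for its own edges.
- An odd network edge charges 1/2 to each end.
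- An even network edge in the tree is used at least twice. It charges 2 to its child end.

The total charge is at most the length of the tour.

*Copy nodes.* The two paths cost at least 2 by (2).

- With no odd network edge, the edge to the parent adds 2.
- With four odd network edges, these add 2.
- With two odd network edges, these add 1. If they meet different ports, one of the two paths is even, so the paths cost at least 3 − 2/K.

So every copy node pays at least 3, and a defective one pays at least 4 − 2/K.

*Check nodes.* The two paths cost at least 2p.

- With two odd network edges, these add 1.
- With none, all edges at R are even. The edge from R to its parent then adds at least 1.
- With one or three, Ro is odd and one of the paths is even. The charge is at least $\frac12+\frac12+3p-2p/K$.

So every check pays at least 1 + 2p, and a violated one pays at least p − 2p/K more. This proves soundness.

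Since 0.366/18.25 > 1/50, Theorem 1(1) follows.

### 6.2 Asymmetric TSP

Again create a hub.

- A copy node becomes one bidirected K-path of length 1, with ends $u_0,u_1$. Its incoming edge of polarity π is attached to $u_\pi$. Its outgoing edge of polarity π is attached to $u_{1-\pi}$.
- A check node becomes one vertex, joined to the hub by a bidirected K-path of length p.
- A network edge becomes a *forward arc* in its own direction. The length is 1 between two copy nodes, and 1/2 between a copy node and a check node. We also add the *reverse arc*, with three times that length.

Put $b=2\cdot\frac{21}4+p=11.25$. Every gadget pays for its own path. A copy node also pays 1/2 for each traversal of an incident forward arc, and 3/2 for each traversal of an incident reverse arc. These charges sum to the length of the tour.

**Completeness.** Use once each forward arc with $z_e=\pi_e$. Each copy gadget is entered at one end and left at the other. Traversing its path once gives cost 2.

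A satisfied check has one or three used arcs. Its three arcs are neither all incoming nor all outgoing, so its imbalance is ±1. One traversal of its path, in the appropriate direction, balances it at cost p.

A violated check has imbalance 0 or ±2. Two traversals of its path balance it and visit the path's vertices. The hub is balanced because all other vertices are.

As before, at most δn components miss the hub. Two components can be merged at cost at most 4 by adding an arc and its reverse.

**Soundness.** Define z by letting $z_e+\pi_e+1$ be the parity of e. As before, z is a state. A copy node is non-defective exactly when its odd network edges are the two edges of one polarity. A check is violated exactly when it has an even number of odd network edges.

A copy gadget is entered and left at least once, so it pays at least 2. If it is entered more than once, or if an incident reverse arc is used, it pays at least 3.

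Otherwise the tour uses exactly one incoming and one outgoing forward arc of the gadget. If these have the same polarity, the node is non-defective. If not, they meet the same end of the path. The path is then even, and the node pays at least 3 − 2/K by (2).

Every check pays at least p. The path of a violated check is even, so it pays at least 2p − 2p/K. This proves soundness.

Since 0.366/11.25 > 1/31, Theorem 1(2) follows.

### 6.3 Graphic TSP

Modify the construction of Section 6.1 so that every edge has length 1.

- The two ports of a copy node are joined by two paths of three edges.
- A check node becomes a triangle R, g, h. Each of g and h is joined to the hub by a path of three edges.

Network edges are attached as before. Any parallel edges do not affect the metric. By (2), a three-edge path costs at least 3 if odd and at least 4 if even. Put $b=7\cdot\frac{21}4+8=44.75$.

**Completeness.** Use the network edges and paths as in Section 6.1. A copy node costs 7.

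At a check with two used network edges, add gh. At a check with none, add gR and Rh. Both cases cost 8. At a violated check, add gh and Rg, and double the path from g to the hub. Merge the components as before.

**Soundness.** Use the state and the charging scheme of Section 6.1. The same case analysis shows that every copy node pays at least 7, and a defective one at least 8.

For a check node, let θ be the number of traversals of edges of its triangle.

Suppose the check is satisfied. Its two paths then have the same parity. If both are even, they cost at least 8. If both are odd, they cost at least 6, and θ ≥ 1. Then either θ ≥ 2, or only gh is used. In the latter case the network edges charge at least 1 to R, through two odd edges or through the edge to its parent. So the check pays at least 8.

Suppose the check is violated. Exactly one of its paths is odd, so the paths cost at least 7. Also, R has odd degree within the triangle. If θ ≥ 2, the check pays at least 9. If θ = 1, we may assume the used edge is Rg. Then h can be reached only along its own path, which is even and fully used, and so costs at least 6. Again the check pays at least 9.

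Since 9 ≥ 8 + p, soundness holds. Finally, 0.366/44.75 > 1/123, which proves Theorem 1(3). ∎
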